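\documentclass[twoside,12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb,mathptmx}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cO}{{\cal O}}
\newcommand{\E}{{\cal E}}
\newcommand{\V}{{\cal V}}
\newcommand{\cT}{{\cal T}}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
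\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title{On non-rigid $p$-adic representations of the fundamental group in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a positive characteristic version of the factorization theorem of C.~Simpson and K.~Zuo for $p$-adic representations in an arbitrary simple group $G$. On a smooth projective variety over $\overline{\FF}_p$, all but finitely many Zariski dense arithmetic representations that are not cohomologically rigid come from varieties of dimension less than $2e\dim G$, where $e$ is the ramification index of the trace field. The variety is not assumed to lift.
\end{abstract}

\section*{Introduction}

One of the main applications of non-abelian Hodge theory says that local systems with simple monodromy can move only if they come from varieties of small dimension. C.~Simpson proved in \cite{Si} that a non-rigid Zariski dense representation of the fundamental group of a complex projective manifold in ${\rm SL}_2(\CC)$ comes from an orbicurve (see also \cite{CS}). K.~Zuo extended this in \cite{Zu} to all simple groups $G$, with curves replaced by varieties of dimension at most the rank of $G$. The known proofs depend on harmonic maps.

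In \cite{La} A.~Langer proposed to carry Simpson's theory over to characteristic $p$, starting with its unitary part. There the role of unitary flat bundles is played by numerically flat bundles. The local systems that belong to this part of the theory are the continuous representations of the \'etale fundamental group with $p$-adic coefficients. They correspond to unit-root $F$-crystals, and their reductions are numerically flat bundles.

The aim of this paper is to prove a factorization theorem for such representations. Let $X$ be a smooth projective variety over $k=\overline{\FF}_p$, let $G$ be an adjoint simple group over $\Qpb$, and let $\rho:\pi_1(X)\to G(\Qpb)$ be continuous with Zariski dense image. We call $\rho$ \emph{arithmetic} if it extends to the fundamental group of a model of $X$ over a finite field, and \emph{cohomologically rigid} if $H^1(\pi_1(X),\Ad\rho)=0$. The traces of $\Ad\rho$ generate a finite extension of $\QQ_p$, whose ramification index is denoted by $e(\rho)$.

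We say that $\rho$ \emph{factors through dimension $c$} if there are a generically finite dominant morphism $X'\to X$ and a dominant rational map $X'\dashrightarrow S$, with geometrically irreducible generic fibre and $\dim S=c$, such that the restriction of $\rho$ to the Galois group of $k(X')$ factors through the Galois group of $k(S)$.

\begin{Theorem}\label{main}
Up to conjugation, all but finitely many Zariski dense arithmetic representations $\rho:\pi_1(X)\to G(\Qpb)$ are cohomologically rigid or factor through dimension less than $2e(\rho)\dim G$.
\end{Theorem}

There is no assumption on $p$ or on $G$, and $X$ need not lift even modulo $p^2$. The bound depends neither on $X$ nor on the residue degree of the trace field. Let us call $\rho$ \emph{big} if it does not factor through dimension less than $\dim X$.

\begin{Corollary}
If $\dim X\ge 2\dim G$ then all but finitely many big Zariski dense arithmetic representations of $\pi_1(X)$ in $G(\Qpb)$ with unramified trace field are cohomologically rigid.
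\end{Corollary}

Theorem \ref{main} is deduced from a criterion concerning a single representation. Let $H^i_{\rm cris}(\Ad\rho)$ denote the rational crystalline cohomology of $X$ with coefficients in the crystal attached to $\Ad\rho$. The cup product and the Lie bracket give a pairing $H^1_{\rm cris}(\Ad\rho)\times H^1_{\rm cris}(\Ad\rho)\to H^2_{\rm cris}(\Ad\rho)$, denoted by $[\ ,\ ]$.

\begin{Theorem}\label{criterion}
Let $\rho$ be a Zariski dense arithmetic representation which is not cohomologically rigid. Assume that some non-zero $a\in H^1_{\rm cris}(\Ad\rho)$ satisfies $[a,b]=0$ for all $b\in H^1_{\rm cris}(\Ad\rho)$. Then $\rho$ factors through dimension less than $2e(\rho)\dim G$.
\end{Theorem}

These results are weaker than the complex theorem in several respects. We treat only arithmetic representations, we allow finitely many exceptions, and our bound is larger than the rank of $G$ and involves $e(\rho)$. The method says nothing about general $\ell$-adic local systems. As far as we know, however, no such theorem has appeared for varieties that do not lift. The closest works are those of R.~Krishnamoorthy and A.~P\'al \cite{KP}, who study the part of \cite{CS} concerning abelian varieties, and of H.~Esnault and M.~Kerz \cite{EK}, who study arithmetic points of $\ell$-adic deformation spaces.

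\medskip

Our substitute for a Higgs field is a class of slope one in $H^1_{\rm cris}(\Ad\rho)$. At the generic point it is given by finitely many elements of the $p$-adic completion of the multiplicative group. Vanishing of cup products makes their logarithmic differentials linearly dependent, not only on $X$ but on every purely inseparable cover of $X$. This forces the fields generated by their $p^n$-th roots to grow slowly, and slow growth produces the rational functions that define the fibration.

Several ideas are borrowed. Recovering subfields from a completed multiplicative group is the method of F.~Bogomolov and Yu.~Tschinkel \cite{BT}, who work with $\ell\ne p$. Proposition \ref{integrals} is close in spirit to C.-L.~Chai's rigidity theorem \cite{Ch}. The use of differentials on all inseparable covers at once recalls the Frobenius flocks of \cite{BDP}. Killing products by weights is an argument of P.~Deligne (cf.~\cite{Pr}), and Lemma \ref{versal} is an instance of Kuranishi's construction (cf.~\cite{GM}; for moduli of crystals on liftable varieties see \cite{OS}).

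\medskip

The paper is organized as follows. Section 1 contains the facts that we need about unit-root crystals. In Section 2 we construct fibrations from slowly growing towers of inseparable extensions. In Section 3 we introduce degenerate classes and show that they lead to factorization. In Section 4 we obtain such classes from cup products and prove Theorem \ref{criterion}. In Section 5 we use boundedness of numerically flat bundles to prove Theorem \ref{main}.

\subsection{Notation and conventions}

Throughout, $X$ is a smooth connected projective variety over $k=\overline{\FF}_p$, $W=W(k)$, $\sigma$ is the Frobenius of $W$, and $d=\dim G$. All representations are continuous.

By $L$ we denote a finite extension of $\QQ_p$, with ring of integers $O$, uniformizer $\pi$, ramification index $e$ and residue field $\FF$ of order $p^N$.

A Zariski dense $\rho$ can be conjugated into the group of rational points of a form of $G$ over its trace field (see \cite{Vi}). We write $V$ for the Lie algebra of this form and, unless stated otherwise, $L$ is the trace field. Thus $V$ is an absolutely irreducible self-dual representation of $\pi_1(X)$ of dimension $d$ over $L$. Its $eN$ Galois conjugates are pairwise non-isomorphic, so it is also irreducible over $\QQ_p$. An arithmetic extension of $\rho$ normalizes the image of $\rho$, and hence preserves $V$.

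\section{Preliminaries}

In this section we fix notation for crystalline cohomology and prove an elementary lemma on exact forms.

\subsection{Unit-root crystals}

Let $U$ be a representation of $\pi_1(X)$ over $L$ and let $\Lambda\subset U$ be a stable $O$-lattice. It defines a unit-root $F$-crystal on $X/W$ with an action of $O$ (see \cite{Cr}). We have $W\otimes_{\ZZ_p}O=\prod_{j\in\ZZ/N}O_j$, where the rings $O_j$ are totally ramified over $W$ and $\sigma\otimes1$ maps $O_j$ onto $O_{j+1}$. Put $\Lambda_j=\Lambda\otimes_OO_j$. The crystal decomposes accordingly, and so does its rational cohomology, which we denote by
$$H^i(U)=\bigoplus_{j\in\ZZ/N}H^i_j(U).$$
The Frobenius $\varphi$ is $\sigma$-linear and $L$-linear, and it maps $H^i_j(U)$ bijectively onto $H^i_{j+1}(U)$. Its slopes are non-negative. Tensor operations on representations are taken over $L$.

The de Rham--Witt complex gives the following identifications (see \cite[I.3 and II.5]{Il}, and \cite{Et} for unit-root coefficients):
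\begin{align}
H^1(U)^{\varphi=1}&=H^1(\pi_1(X),U),\label{slope0}\\
H^1(U)^{\varphi=p}&=\Big(\varprojlim_n H^0\big(X_{\rm et},\Lambda\otimes \cO_X^*/\cO_X^{*p^n}\big)\Big)\otimes\QQ.\label{slope1}
\end{align}
The second one is induced by $\dlog$.

\subsection{Weights}

If $U$ extends to a model of $X$ over $\FF_q$ then $H^i(U)$ carries a linear Frobenius $\Fr$ commuting with $\varphi$. Purity is always meant with respect to all isomorphisms $\Qpb\simeq\CC$. We use two known theorems:
\begin{enumerate}
\item An absolutely irreducible $F$-isocrystal with determinant of finite order on this model is pure of weight $0$ (see \cite{Ab}, \cite{AE}, \cite{Ke2}).
\item If $U$ is pure of weight $w$ then $H^i(U)$ is pure of weight $w+i$ (see \cite{Ke1}).
\end{enumerate}
In particular, if $\rho$ is arithmetic then $V$ is pure of weight $0$.

\begin{Lemma}\label{symmetry}
If $\rho$ is arithmetic then the slopes of $H^1(V)$ lie in $[0,1]$. If moreover $\rho$ is not cohomologically rigid then $H^1(V)^{\varphi=p}\ne0$.
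\end{Lemma}

\begin{proof}
We can assume that $\FF\subset\FF_q$. Each component of the isocrystal of $V$ is self-dual and pure of weight $0$, so its $L$-function has real coefficients. By purity and the trace formula the same holds for the characteristic polynomial of $\Fr$ on $H^1_j(V)$. Its roots are therefore permuted by $\alpha\mapsto\overline\alpha=q/\alpha$, and the slopes are permuted by $\lambda\mapsto1-\lambda$. Both assertions now follow from non-negativity of the slopes and (\ref{slope0}).
\end{proof}

\subsection{Generic points}

Let $k'$ be an algebraically closed field of characteristic $p$. By a \emph{closed function field} over $k'$ we mean a separable closure of a finitely generated extension of $k'$. This class is stable under finite purely inseparable extensions and under passing to subfields containing some $K^{p^n}$. If $K$ is such a field and $k'\subset k''\subset\overline K$ is algebraically closed then $Kk''$ is a closed function field over $k''$. It should be thought of as the generic point of a geometric generic fibre. We have $\bigcap_nK^{p^n}=k'$.

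The group $\wh{K^*}=\varprojlim K^*/K^{*p^n}$ is a torsion free, $p$-adically complete and separated $\ZZ_p$-module, which we write additively. The map $\dlog:\wh{K^*}/p\to\Omega^1_K$ is injective, and its image is fixed by the Cartier operator $C$. If $K'/K$ is finite and purely inseparable then $\wh{K^*}\to\wh{K'^*}$ is injective, with cokernel killed by a power of $p$.

Now let $K$ be a closed function field over $k$, algebraic over $k(X)$. Let $R\supset W$ be a Cohen ring of $K$ and let $\Omega^\bullet$ be its continuous de Rham complex over $W$. Choose lifts $x_1,\dots,x_n$ of a $p$-basis and the Frobenius lift with $\varphi(x_i)=x_i^p$. The crystal of $\Lambda$ is trivial over $R$. So we have restriction maps
$$H^i_j(U)\to H^i(\Lambda_j\otimes_W\Omega^\bullet)\otimes\QQ,$$
compatible with $\varphi$ and with products.

\begin{Lemma}\label{exact}
Let $c_j\in O$, $j\in\ZZ/N$, be non-zero elements, not all of which are units. Let $\eta_j\in\Lambda_j\otimes\Omega^i$ be forms that become exact after inverting $p$. Assume that
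$$\varphi(\eta_j)\in p^{i-1}c_j\,\big(\eta_{j+1}+\Lambda_{j+1}\otimes d\Omega^{i-1}\big)$$
for all $j$. Then $\eta_j\in c_j\Lambda_j\otimes d\Omega^{i-1}$ for all $j$.
\end{Lemma}

\begin{proof}
The complex $\Omega^\bullet$ is the direct sum of the subcomplexes $\bigoplus_Ix^\alpha\varphi(R)\dlog x_I$, where $0\le\alpha_l<p$. After inverting $p$, the summand with $\alpha=0$ is the image of $\varphi$. The projection onto it gives a left inverse $\psi$ of $\varphi$, which commutes with $d$ and maps $\Omega^{i-1}$ into $p^{1-i}\Omega^{i-1}$.

Write $B_j=\Lambda_j\otimes d\Omega^{i-1}$. If $\eta_{j+1}\in\pi^{-c}B_{j+1}$ with $c\ge0$ then, applying $\psi$, we get $\eta_j\in c_j\pi^{-c}B_j$. Going backwards around $\ZZ/N$ sufficiently many times we see that $\eta_j\in B_j$ for all $j$. One more step gives the assertion.
\end{proof}

\section{Towers of inseparable extensions}

In this section we show that slow growth of a tower of $p$-power roots is always caused by a fibration.

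\medskip

Let $K$ be a closed function field over $k'$ and let $Q\subset\wh{K^*}$ be a finitely generated $\ZZ_p$-submodule. Let $K_n\subset K$ be the field generated over $K^{p^n}$ by representatives of the elements of $Q$ modulo $p^n$. Then $Q\subset\wh{K_n^*}$, and $K_{n+1}$ is generated over $K_n^p$ by representatives of $Q$ in $K_n^*/K_n^{*p}$. Hence
$$\delta_n:=\log_p[K_{n+1}:K_n^p]$$
is the dimension of the span of $\dlog Q$ in $\Omega^1_{K_n}$. A linear relation over $K_{n+1}$ gives one over $K_n$. So the sequence $\delta_n$ is non-decreasing, and it is eventually equal to some number $\delta(Q)\le\rk Q$. Since $\log_p[K_n:K^{p^n}]=\delta_0+\dots+\delta_{n-1}$, we have
\begin{equation}\label{growth}
\log_p[K(Q^{1/p^n}):K]=n\,\delta(Q)+O(1),
\end{equation}
where $K(Q^{1/p^n})=K_n^{1/p^n}$ is the smallest purely inseparable extension of $K$ in which all elements of $Q$ become divisible by $p^n$.

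\begin{Lemma}\label{maximal}
If $\delta(Q)=\rk Q$ then there is a constant $c>0$ with the following property. If $K'/K$ is finite and purely inseparable and $Q'\subset\wh{K'^*}$ is a submodule containing $Q$ with finite index, then $[K':K]\ge c\,[Q':Q]$.
\end{Lemma}

\begin{proof}
Fix $n$ with $\delta_n=\rk Q$. Every basis of $Q$ is represented by $p$-independent elements of $K_n$. Taking a basis adapted to $Q'$ we get $[K':K_n]\ge[Q':Q]$.
\end{proof}

\begin{Proposition}\label{integrals}
If $\delta(Q)<\rk Q$ then there is an algebraically closed field $k'\subset k''\subset\overline K$, of transcendence degree at most $\delta(Q)$ over $k'$, such that $Q\to\wh{(Kk'')^*}$ is not injective.
\end{Proposition}

\begin{proof}
We use induction on $\delta=\delta(Q)$. Replacing $K$ by some $K_m$ we can assume that $\delta_n=\delta$ for all $n$.

We first claim that $\bigcap_nK_n\ne k'$. Suppose otherwise, and let $Z_n$ be the kernel of
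$$\dlog:(Q/pQ)\otimes_{\FF_p}K_n\to\Omega^1_{K_n}.$$
Then $Z_n\otimes_{K_n}K\subset Z_0$, and both spaces have dimension $\rk Q-\delta>0$. So $Z_0$ is defined over every $K_n$, and hence over $k'$. The space of relations with coefficients in $k'$ is stable under taking $p$-th roots of the coefficients, as one sees by applying $C$. It is therefore defined over $\FF_p$.

This gives $q\in Q\setminus pQ$ with $\dlog q=0$ in $\Omega^1_{K_n}$ for all $n$. Then $Q'=Q+\ZZ_p\,p^{-1}q$ is contained in $\wh{K_n^*}$ for all $n$, so it defines the same fields $K_n$ as $Q$. Repeating the argument we get an infinite strictly increasing sequence of submodules of $(Q\otimes\QQ)\cap\wh{K^*}$. But this module is finitely generated, because $\wh{K^*}$ is $p$-adically separated. This proves the claim.

Take $y\in\bigcap_nK_n$ not in $k'$ and let $k_1$ be the algebraic closure of $k'(y)$. We have $\log_p[K^{p^n}(y):K^{p^n}]=n+O(1)$. Therefore $\delta\ge1$ and
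$$\log_p[K_nk_1:K^{p^n}k_1]\le\log_p[K_n:K^{p^n}(y)]=n(\delta-1)+O(1).$$
If $Q\to\wh{(Kk_1)^*}$ is not injective then we take $k''=k_1$. Otherwise, by (\ref{growth}), the invariant $\delta$ of the image is at most $\delta-1$, and we apply the induction hypothesis to $Kk_1$ over $k_1$.
\end{proof}

\section{Degenerate classes of slope one}

In this section we define degenerate classes and prove that their existence implies factorization. No arithmeticity is needed here.

\medskip

From now on $K$ is a separable closure of $k(X)$ and $\Gamma=\Gal(K/k(X))$. This group acts also on the perfect closure of $K$. Let $U$ be an $r$-dimensional representation of $\pi_1(X)$ over $L$ and let $b\in H^1(U)^{\varphi=p}$. By (\ref{slope1}), $b$ is determined by a $\Gamma$-invariant element of $U\otimes_{\ZZ_p}\wh{K^*}$. We regard this element as an equivariant $\QQ_p$-linear map
$$\beta:P=\Hom_{\QQ_p}(U,\QQ_p)\to\wh{K^*}\otimes\QQ.$$
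Note that $P$ is an $r$-dimensional representation over $L$.

A \emph{model} of $b$ is a pair $(K',M)$, where $K'/K$ is a finite purely inseparable $\Gamma$-stable extension and $M\subset P$ is a $\Gamma$-stable $O$-lattice with $\beta(M)\subset\wh{K'^*}$. Let $\Lambda\subset U$ be the $\ZZ_p$-dual of $M$, so that $b\in\Lambda\otimes\wh{K'^*}$. Lifting to a Cohen ring $R$ of $K'$ and applying $\dlog$, we get closed forms $\theta_j\in\Lambda_j\otimes\Omega^1$ representing the components of $b$. For a unit $u\in R$ we have $\varphi(u)/u^p\in1+pR$. Hence
\begin{equation}\label{theta}
\varphi(\theta_j)\in p\,(\theta_{j+1}+\Lambda_{j+1}\otimes dR).
\end{equation}
Let $\bar\theta_j^1,\dots,\bar\theta_j^r\in\Omega^1_{K'}$ be the coordinates of $\theta_j$ modulo $\pi$ in some basis of $\Lambda_j$.

\begin{Definition}
The class $b$ is \emph{degenerate} if for every model there exists $j$ such that $\bar\theta_j^1,\dots,\bar\theta_j^r$ are linearly dependent over $K'$.
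\end{Definition}

Below, $\ell$ denotes the length of an $O$-module.

\begin{Lemma}\label{step}
If $b$ is degenerate then for every model $(K',M)$ there is a model $(K'',M')$ such that $K'\subset K''$, $M\subsetneq M'\subset\pi^{-1}M$ and
$$\log_p[K'':K']\le\ell(M'/M)-1.$$
\end{Lemma}

\begin{proof}
The annihilator of $\pi\Lambda$ in $M/pM$ is $p\pi^{-1}M/pM$. So the reduction of $\sum_j\theta_j$ modulo $\pi$ is the $\FF_p$-linear map
$$\vartheta:M/\pi M\to\Omega^1_{K'},\qquad \vartheta(m)=\dlog\beta(p\pi^{-1}m).$$
We can write uniquely $\vartheta=\sum_\tau\vartheta_\tau$, where $\tau$ runs over the embeddings $\FF\to k$ and $\vartheta_\tau$ is $\tau$-linear. Since $C\circ\vartheta=\vartheta$, the Cartier operator permutes the maps $\vartheta_\tau$ cyclically.

For an $\FF$-subspace $H\subset M/\pi M$ let $r(H)$ be the dimension of the $K'$-span of $\vartheta(H)$. Let us show that $r(H)<\dim H$ for some $H$.

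By assumption, for some $\tau$ the map $(M/\pi M)\otimes_{\FF,\tau}K'\to\Omega^1_{K'}$ induced by $\vartheta_\tau$ is not injective. Writing an element of the kernel with the least possible number of terms, we get a relation
$$\sum_{i=1}^t\chi_i\,\vartheta_\tau(m_i)=0,$$
in which both the $m_i$ and the $\chi_i\in K'$ are linearly independent over $\FF$. We can assume that $\chi_1=1$. Then the algebraic closure $k'$ of $k(\chi_2,\dots,\chi_t)$ has transcendence degree $c\le t-1$ over $k$.

In $\Omega^1_{K'k'}$ the $\chi_i$ are constants. So applying $C^{Nn}$ gives
$$\sum_i\chi_i^{1/p^{Nn}}\vartheta_\tau(m_i)=0\qquad\hbox{for all }n\ge0.$$
The Moore determinant of $\chi_1,\dots,\chi_t$ is non-zero. Hence all $\vartheta_\tau(m_i)$ vanish in $\Omega^1_{K'k'}$, and by applying $C$ we get the same for all the other embeddings. Thus for $H=\sum\FF m_i$ the set $\vartheta(H)$ lies in the kernel of $\Omega^1_{K'}\otimes K'k'\to\Omega^1_{K'k'}$. This map is surjective, so its kernel has dimension $c$. Therefore $r(H)\le t-1<\dim H$.

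The function $\epsilon(H)=\dim H-r(H)$ is $\Gamma$-invariant and satisfies
$$\epsilon(H_1+H_2)+\epsilon(H_1\cap H_2)\ge\epsilon(H_1)+\epsilon(H_2).$$
So there is a largest subspace $H$ on which $\epsilon$ attains its maximum. It is $\Gamma$-stable and $\epsilon(H)\ge1$. Let $\tilde H\subset M$ be its preimage and put $M'=\pi^{-1}\tilde H$. Let $K''$ be obtained from $K'$ by adjoining $p$-th roots of representatives of $\beta(pM')$. Then $(K'',M')$ is a model, $\ell(M'/M)=\dim H$ and $[K'':K']=p^{r(H)}$.
\end{proof}

The next lemma is the place where we use that $b$ is defined on a proper variety.

\begin{Lemma}\label{fibres}
Assume that all constituents of $U\otimes_{\QQ_p}\Qpb$ are Galois conjugates of $\Ad\rho$. Let $k''\subset\overline K$ be algebraically closed of transcendence degree $c$ over $k$. If some non-zero $q\in\beta(P)\cap\wh{K^*}$ vanishes in $\wh{(Kk'')^*}$ then $\rho$ factors through dimension $c$.
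\end{Lemma}

\begin{proof}
Choose a finitely generated extension $E$ of $k$ with algebraic closure $k''$. After a finite extension of $E$, the field $k(X)E$ is the function field of a geometrically integral and geometrically normal projective $E$-variety $Y$ with a morphism to $X$.

Put $\Delta=\Gal(Kk''/k(X)k'')\subset\Gamma$. This is the kernel of the surjection from the Galois group of $k(X)E$ onto that of $E$, so we need to show that $\rho(\Delta)=1$. The group $\Delta$ is normal in an open subgroup of $\Gamma$, and $G$ is adjoint and simple. Hence $\rho(\Delta)$ is trivial or Zariski dense. In the second case the quotient $\beta(P)$ of $P$ has no non-zero $\Delta$-invariants. So it suffices to prove that $\Delta$ fixes $q$.

Multiplying $q$ by a power of $p$, we can assume by (\ref{slope1}) that for every $n$ its class modulo $p^n$ comes from a section of $\cO^*/\cO^{*p^n}$ on a finite \'etale cover of $X$. Let $Y_n$ be the corresponding connected cover of $Y$, and let $E_n\subset k''$ be its field of constants. Then $q$ is represented modulo $p^n$ by a rational function $h$ on $Y_n$ with divisor $p^nD$, where $D$ is a Cartier divisor.

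By assumption $h$ is a $p^n$-th power in $Kk''$. This field is separable over the function field of $Y_n\otimes_{E_n}k''$, so $h$ is a $p^n$-th power already on this normal variety. Hence $D$ is principal over $k''$, and by properness also over $E_n$. It follows that $h$ is the product of an element of $E_n^*$ and a $p^n$-th power. So the image of $q$ in $\wh{(KE)^*}$ is fixed by $\Delta$ modulo $p^n$ for every $n$. Since $\wh{K^*}\to\wh{(KE)^*}$ is injective, $q$ is fixed by $\Delta$.
\end{proof}

\begin{Proposition}\label{factor}
Let $\rho$ be Zariski dense and put $e=e(\rho)$.
\begin{enumerate}
\item If for some finite unramified extension $L'/L$ there is a non-zero degenerate class in $H^1(V\otimes_LL')^{\varphi=p}$ then $\rho$ factors through dimension less than $ed$.
\item Let $0\to V\to U\to V\to0$ be a non-split extension of representations over $L$. If there is a degenerate class in $H^1(U)^{\varphi=p}$ with non-zero image in $H^1(V)$ then $\rho$ factors through dimension less than $2ed$.
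\end{enumerate}
\end{Proposition}

\begin{proof}
We start with a model $(K,M_0)$ and apply Lemma \ref{step} repeatedly. At each step the length grows by at most $r$. So we get models $(K^{(i)},M_i)$ such that $\ell_i=\ell(M_i/M_0)$ tends to infinity and
\begin{equation}\label{cost}
\log_p[K^{(i)}:K]\le\Big(1-\frac1r\Big)\ell_i.
\end{equation}
Put $Q=\beta(M_0)$. By Proposition \ref{integrals} and Lemma \ref{fibres} it suffices to find a submodule $Q'\subset Q$ such that $\delta(Q')$ is smaller than both $\rk Q'$ and the asserted bound. Recall that an irreducible representation has only finitely many stable lattices up to homothety.

In the first case $r=d$, and $M_i$ contains $\pi^{-u_i}M_0$ with $\ell_i=du_i+O(1)$. By (\ref{growth}) and (\ref{cost}) we get $\delta(Q)\le e(d-1)$. On the other hand, $Q\otimes\QQ$ is a non-zero quotient of a sum of copies of the $\QQ_p$-dual of $V$. So $\rk Q\ge ed$, and we can take $Q'=Q$.

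In the second case $r=2d$. Let $P_0\subset P$ be the dual of the quotient $V$ of $U$. The map $\beta$ is non-zero on $P_0$, so it is injective there, and $Q_0=\beta(M_0\cap P_0)$ has rank $eNd$. Up to bounded index, $M_i\cap P_0$ is $\pi^{-u_i}(M_0\cap P_0)$, and the image of $M_i$ in $P/P_0$ is $\pi^{-v_i}$ times that of $M_0$. The differences $v_i-u_i$ are bounded from above. Indeed, otherwise the class of the extension would be infinitely divisible by $\pi$ in a finitely generated $O$-module, and the extension would split. Therefore
$$\ell_i=d(u_i+v_i)+O(1)\le2du_i+O(1),$$
and (\ref{cost}) gives $\delta(Q_0)\le e(2d-1)$. If $N\ge2$ then we can take $Q'=Q_0$.

Finally, let $N=1$. A non-zero kernel of $\beta$ would split the extension over $\QQ_p$, and hence also over $L$. So $\beta$ is injective, $\rk Q=2ed$ and $[\beta(M_i):Q]=p^{\ell_i}$. Comparing (\ref{cost}) with Lemma \ref{maximal} we see that $\delta(Q)<\rk Q$. So we can take $Q'=Q$.
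\end{proof}

\section{Cup products}

In this section we prove Theorem \ref{criterion}. A class of positive slope is handled by a computation at the generic point, and a class of slope zero by weights.

\medskip

Let $U$ be a representation over $L$ with $H^0(U)=0$, and fix a stable lattice $\Lambda\subset U$. Let $a\in H^1_0(U)$ be a non-zero class such that $\varphi^N(a)=\pi^sa$, where $0<s\le eN$.

\begin{Lemma}\label{hodge}
Let $K'/K$ be finite and purely inseparable, with Cohen ring $R$. There exist integers $0\le m_j\le e$ with sum $s$, and closed forms $\omega_j\in\Lambda_j\otimes\Omega^1$ representing non-zero multiples of $\varphi^j(a)$, such that
$$\varphi(\omega_j)\in\pi^{m_j}(\omega_{j+1}+\Lambda_{j+1}\otimes dR)$$
for all $j\in\ZZ/N$, and $\omega_j\not\equiv0\bmod\pi$ for some $j$ with $m_j>0$.
\end{Lemma}

\begin{proof}
Let $\E_j$ be the extension of the trivial isocrystal defined by $\varphi^j(a)$. Since $H^0(U)=0$, the Frobenius induces canonical maps $\varphi:\E_j\to\E_{j+1}$, $j\in\ZZ/N$, whose composition acts on the trivial quotient as $\pi^s\sigma^N$.

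By a \emph{chain} we mean sections $y_j$ of $\E_j$ over $R[1/p]$ mapping to powers of $\pi$, together with integers $m_j$ as in the statement, such that
$$\nabla y_j\in\Lambda_j\otimes\Omega^1,\qquad\varphi(y_j)\in\pi^{m_j}(y_{j+1}+\Lambda_{j+1}\otimes R).$$
Chains exist: one chooses the $m_j$, takes arbitrary lifts of the appropriate powers of $\pi$, and multiplies all of them by a large power of $\pi$. It suffices to find a chain for which the forms $\omega_j=\nabla y_j$ have the last property in the statement. Assume that there is no such chain.

Given a chain, put $n_j=\min(m_j,1)$, $y_j'=\pi^{-n_j}y_j$ and $m_j'=m_j-n_j+n_{j+1}$. Then $0\le m_j'\le e$ and, by our assumption, $\nabla y'_j$ is integral. If $n_{j+1}=0$ then the condition on $\varphi(y'_j)$ holds. If $n_{j+1}=1$ then
$$\varphi(y_j')=\pi^{m_j'}y'_{j+1}+\pi^{m_j'-1}u$$
with $u$ integral. Let us apply $\nabla$ and use that $\varphi(\Omega^1)\subset p\Omega^1$. We get $du\equiv0\bmod\pi$, so $u\equiv\varphi(v)\bmod\pi$ for some $v\in\Lambda_j\otimes R$. After replacing $y_j'$ by $y_j'-\pi^{m_j'-1}v$ the condition holds for $j$, and the other conditions are not affected. So we obtain a new chain.

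Let us repeat this construction. The sum of the exponents of the images of the $y_j$ decreases at each step, and their differences stay bounded. So each exponent tends to $-\infty$. Rescaling $y_0$, we get lifts $z_i\in\E_0$ of $1$ such that $\nabla z_i\to0$ and $(\varphi^N-\pi^s)z_i\to0$. As $s>0$, the operator $\varphi^N-\pi^s$ on $\Lambda_0\otimes R$ is injective modulo $\pi$, so it is an isometry. Hence the $z_i$ converge to a horizontal lift $z$ of $1$. It is the only lift with $\varphi^N(z)=\pi^sz$.

It remains to show that this is impossible. We have $K'\subset K^{1/p^{Nt}}$ for some $t$, and the Frobenius identifies $(F^{Nt})^*\E_0$ with $\E_0$. So we can assume that $K'=K$. Let $\Spec A_0$ be the universal \'etale cover of an affine open subset of $X$, and let $A$ be a $p$-adically complete lifting of $A_0$ with a lift of Frobenius. Since $\E_0$ is an isocrystal, we can choose $R$ and its Frobenius compatibly with $A$.

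Write $z=z_A+v$, where $z_A$ is a lift of $1$ over $A[1/p]$. Then $(\varphi^N-\pi^s)v\in\Lambda_0\otimes A[1/p]$. An element of $K$ whose $p^N$-th power is in $A_0$ belongs to $A_0$, because $A_0$ is normal and $K$ is separable over its field of fractions. By successive approximation modulo powers of $\pi$ we get $v\in\Lambda_0\otimes A[1/p]$. By uniqueness, these sections descend and glue to a splitting of $\E_0$ on $X$. This contradicts $a\ne0$.
\end{proof}

\begin{Proposition}\label{positive}
Let $L$ be a finite unramified extension of the trace field, and let $U$ be the extension of scalars of $V$ to $L$. Let $a$ be as above and let $b\in H^1(U)^{\varphi=p}$. If $[a,b]=0$ then $b$ is degenerate.
\end{Proposition}

\begin{proof}
Let $\xi_1,\dots,\xi_d$ be a basis of $U$ and let $\iota_i$ be the contractions with the dual basis. Consider the equivariant map
$$\mu:U\otimes{\textstyle\bigwedge^{d-1}}U\to U\otimes{\textstyle\bigwedge^{d-2}}U,\qquad\mu(x\otimes w)=\sum_i[x,\xi_i]\otimes\iota_iw.$$
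Choosing a volume form, we identify $\mu$ with the map sending $T\in\End U$ to the alternating map $(x,y)\mapsto[Tx,y]-[Ty,x]$. Let $\langle\ ,\ \rangle$ be the Killing form. If $\mu(T)=0$ then $\langle[Tx,y],z\rangle$ is symmetric in $x,y$ and antisymmetric in $y,z$. Such a form is zero, so $T=0$.

Thus $\mu$ is injective, and by semisimplicity it has an equivariant left inverse. It sends $a\cup b^{\wedge(d-1)}$ to a multiple of $[a,b]\cup b^{\wedge(d-2)}=0$. Hence
$$a\cup b^{\wedge(d-1)}=0\quad\hbox{in }H^d\big(U\otimes{\textstyle\bigwedge^{d-1}}U\big).$$
Applying $\varphi$ we get the same for all $\varphi^j(a)$.

Now take a model $(K',M)$ of $b$, with forms $\theta_j$, and take the forms $\omega_j$ given by Lemma \ref{hodge}. The two lattices involved need not coincide. The forms
$$\eta_j=\omega_j\wedge\theta_j^{\wedge(d-1)}/(d-1)!$$
have as coordinates the products $\omega_j^i\wedge\bigwedge_{l\ne t}\theta_j^l$, so they are integral. They become exact after inverting $p$. By (\ref{theta}) they satisfy the assumption of Lemma \ref{exact} with $c_j=\pi^{m_j}$.

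Choose $j$ with $m_j>0$ and $\omega_j\not\equiv0\bmod\pi$. Then $\eta_j\equiv0\bmod\pi$. If $\bar\theta_j^1,\dots,\bar\theta_j^d$ were linearly independent then each $\bar\omega^i_j$ would lie, for every $t$, in the span of the $\bar\theta^l_j$ with $l\ne t$. This would give $\bar\omega_j=0$, a contradiction.
\end{proof}

\begin{Remark}
Propositions \ref{factor} and \ref{positive} show that a Zariski dense $\rho$, arithmetic or not, factors through dimension less than $e(\rho)\dim G$ as soon as there is a non-zero $b\in H^1(V)^{\varphi=p}$ with $[b,b]=0$. This is a theorem of Castelnuovo--de Franchis type with coefficients.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{criterion}]
By Lemma \ref{symmetry} we can choose a non-zero $b\in H^1(V)^{\varphi=p}$. Let
$$Z=\{a\in H^1(V):[a,H^1(V)]=0\}.$$
This is a $\varphi$-stable $W\otimes L$-submodule, compatible with extension of coefficients. It is non-zero by assumption and its slopes lie in $[0,1]$.

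Assume first that $Z$ has a positive slope. By the Dieudonn\'e--Manin classification, after a finite unramified extension of $L$ there is a non-zero $a\in Z\cap H^1_0(V)$ with $\varphi^N(a)=\pi^sa$ and $0<s\le eN$. Then $b$ is degenerate by Proposition \ref{positive}, and we conclude by Proposition \ref{factor}(1).

Now assume that $Z$ has slope $0$. Then $Z_0=Z^{\varphi=1}$ is a non-zero $L$-subspace of $H^1(\pi_1(X),V)$. It is stable under $\Fr$ and pure of weight $1$. The tautological class in $H^1(\pi_1(X),V\otimes Z_0^\vee)$ is $\Fr$-invariant, so it comes from the model of $X$ over a finite field. Via the adjoint action it defines an extension
$$0\to V\otimes Z_0^\vee\to\tilde U\to V\to0$$
on this model. The connecting map $H^1(V)\to H^2(V)\otimes Z_0^\vee$ is given by the bracket, so it vanishes. As $H^0(V)=0$, we get an exact sequence
$$0\to H^1(V)^{\varphi=p}\otimes Z_0^\vee\to H^1(\tilde U)^{\varphi=p}\to H^1(V)^{\varphi=p}\to0.$$
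Its outer terms have weights $0$ and $1$. So $b$ has a unique lift $\tilde b$ in the weight $1$ part of the middle term.

The class $\tilde b^{\wedge2d}$ lies in the weight $2d$ part of $H^{2d}(\bigwedge^{2d}\tilde U)$. But $\bigwedge^{2d}\tilde U$ has a filtration with quotients $\bigwedge^iV\otimes\bigwedge^{2d-i}(V\otimes Z_0^\vee)$, $i\le d$, and these have weights at most $-d$. Therefore $H^{2d}(\bigwedge^{2d}\tilde U)$ has weights at most $d$, and $\tilde b^{\wedge2d}=0$.

Choose a non-zero $a\in Z_0$ and push the extension out along $a:Z_0^\vee\to L$. We get an extension $U$ of $V$ by $V$. It does not split, because $V$ is a direct summand of $\End V$. The image $b'\in H^1(U)^{\varphi=p}$ of $\tilde b$ lifts $b$ and satisfies $(b')^{\wedge2d}=0$.

For any model of $b'$, the forms $\theta_j^1\wedge\dots\wedge\theta_j^{2d}$ therefore satisfy the assumptions of Lemma \ref{exact} with $c_j=p$. So they vanish modulo $\pi$, and $b'$ is degenerate. We conclude by Proposition \ref{factor}(2).
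\end{proof}

\section{Families of crystals}

In this section we prove Theorem \ref{main}. We show that every infinite set of representations has a member which deforms, as an isocrystal, without any change in cohomology.

\medskip

Let $A$ be a noetherian $W$-algebra, complete with respect to an ideal $I$ containing $p$. A \emph{family of crystals} over $A$ is a compatible system of finite locally free crystals on $X\otimes A/(p,I^n)$ relative to $A/I^n$. The cohomology of such a family is a perfect complex of $A$-modules, and its formation commutes with base change (see \cite[Section 7]{BO}).

\begin{Lemma}\label{versal}
Let $T=\Spec A_0$ be a smooth $k$-variety. Let $E$ be a vector bundle on $X\times T$ with an integrable connection along $X$, whose $p$-curvature vanishes. Assume that the relative de Rham cohomology modules of $\End E$ are projective over $A_0$. Then there are a ring $A$ as above and a family $\E$ over $A$ with the following property. Let $W'$ be the ring of integers of a finite extension of $W[1/p]$. Every family over $W'$ whose reduction is isomorphic to some $E_t$, $t\in T(k)$, is the pull back of $\E$ by a continuous homomorphism $A\to W'$.
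\end{Lemma}

\begin{proof}
Let $\tilde A$ be a $p$-adically complete smooth lifting of $A_0$. Cover $X$ by finitely many affine open subsets $X_i$ with \'etale coordinates. Choose formal liftings of the $X_i$ and identifications of these liftings on the overlaps. Then lift to $\tilde A$ the projective modules $E|_{X_i\times T}$, their connections and the gluing maps. No compatibility between these choices is required.

Let $C^\bullet$ be the \v Cech--de Rham complex of $\End E$, and let $\tilde C^i$ be the resulting liftings of its terms. Let $B$ be a noetherian $\tilde A$-algebra with a nilpotent ideal $J\ni p$. An element $c\in\tilde C^1\otimes J$ modifies the lifted connections and gluing maps. The modified data define a crystal if and only if the connections are integrable, the gluing maps are horizontal, and on triple overlaps the gluing maps satisfy the cocycle condition up to the Taylor isomorphism of the connection. Quasi-nilpotence is automatic. All liftings of $E\otimes B/J$ arise in this way.

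We write these conditions as $\Phi(c)=0$, where $\Phi(c)\in\tilde C^2\otimes J$ is functorial in $(B,J)$. To define $\Phi$ for non-integrable connections we fix an order of the coordinates in the Taylor series. This series is finite, since the $p$-curvature vanishes modulo $J$, and it is congruent to the identity modulo $p$. Consequently, for an ideal $J'\subset J$ with $JJ'=0$ and for $c'\in C^1\otimes J'$, we have
$$\Phi(c+c')=\Phi(c)+dc'.$$
Similarly, changing the local modules by $1+g$, where $g\in C^0\otimes J'$, changes $c$ by $dg$.

The complex $C^\bullet$ is bounded and has projective terms and cohomology, so it splits. Write $C^1=dC^0\oplus H\oplus C'$ and $C^2=dC'\oplus C''$, where $H$ represents $H^1$ and $d$ is injective on $C'$. Lift these decompositions to $\tilde A$. By induction on the order of nilpotence of $J$ we obtain two facts:
\begin{enumerate}
\item Every solution of $\Phi(c)=0$ is equivalent to one in $(\tilde H\oplus\tilde C')\otimes J$.
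\item For every $h\in\tilde H\otimes J$ there is a unique $n(h)\in\tilde C'\otimes J$ such that $\Phi(h+n(h))\in\tilde C''\otimes J$.
\end{enumerate}
Both pass to complete rings. Let $A'$ be the completion of the symmetric algebra of the finite projective $\tilde A$-module $\tilde H^\vee$ at the ideal $(p,\tilde H^\vee)$, and let $h$ be the universal element. We define $A$ as the quotient of $A'$ by the ideal generated by the coefficients of $\Phi(h+n(h))$, and $\E$ as the family given by $h+n(h)$. To check the required property, we lift $t$ to a map $\tilde A\to W'$ and apply (1) and (2) to $W'$ with its maximal ideal.
\end{proof}

\begin{Proposition}\label{central}
Every infinite set of pairwise non-conjugate Zariski dense representations $\pi_1(X)\to G(\Qpb)$ contains a representation for which some non-zero $a\in H^1(V)$ satisfies $[a,H^1(V)]=0$.
\end{Proposition}

\begin{proof}
For each representation $\rho_i$ of the set choose a stable lattice in $V_i$, and let $\V_i$ be the component with $j=0$ of its crystal. It is a family of rank $d$ over a finite extension of $W$.

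Modulo $p^n$, homomorphisms between such crystals become constant on a finite \'etale cover. So they come from homomorphisms of representations with coefficients in $W$. Hence $\Hom(\V_i,\V_{i'})\ne0$ only if $\Ad\rho_i$ and $\Ad\rho_{i'}$ are Galois conjugate. A Zariski dense $\rho$ is determined by $\Ad\rho$ up to automorphisms of $G$. So for fixed $i$ this happens for only finitely many $i'$.

The reduction of $\V_i$ is the Frobenius pull back of an \'etale trivializable bundle of rank $d$, with the canonical connection. Such bundles are numerically flat, so they form a bounded family by \cite[Theorem 2.1 and Proposition 5.1]{La}. After passing to an infinite subset, the reductions are therefore the fibres $E_{t_i}$ of a family over a variety $T$ in which the points $t_i$ are dense. The $t_i$ need not be distinct. After shrinking $T$ the assumptions of Lemma \ref{versal} are satisfied.

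We obtain infinitely many closed points $z_i\in\Spec A[1/p]$. Let $S$ be a positive dimensional irreducible component of their Zariski closure, with the reduced structure. On a dense open subset of $S$, the cohomology of $\E$ and that of $\Hom(\bigwedge^2\E,\E)$ are locally free and commute with base change. Choose $z=z_i$ in this subset. The image of $A$ in any artinian quotient $B$ of $\cO_{S,z}$ is finite over $W$. So we get an isocrystal $\E_B$ with coefficients in $B$, which is a deformation of $\E_z$.

Suppose that all these deformations are trivial. Then the complex computing the cohomology of $\V_i^\vee\otimes_W\E$ has non-zero $H^0$ over the completion of $\cO_{S,z}$, and hence at the generic point of $S$. By semicontinuity, $\Hom(\V_i,\V_{i'})\ne0$ for all $z_{i'}\in S$, a contradiction.

So there is a surjection $B\to B_0$ of artinian quotients, with kernel of length one, such that $\E_{B_0}$ is trivial and $\E_B$ is not. Then $\E_B$ differs from the trivial deformation by a non-zero class $a\in H^1(X,\End\E_z)$. If $\cT$ is a tensor construction on $\E$ then the connecting map
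$$H^n(X,\cT_{B_0})\to H^{n+1}(X,\cT_z)$$
is the reduction to $z$ followed by the action of $a$. By the choice of $z$, this map vanishes for $\cT=\E$ and for $\cT=\Hom(\bigwedge^2\E,\E)$.

Extending the coefficients, we regard $a$ as an element of $H^1_0(\End V_i)$. It annihilates the Lie bracket, viewed as an element of $H^0(\Hom(\bigwedge^2V_i,V_i))$. The action on the bracket is a map of semisimple representations $\End V_i\to\Hom(\bigwedge^2V_i,V_i)$. Its kernel consists of the derivations, so it is equal to $V_i$. Therefore $a\in H^1_0(V_i)$. Finally, $a$ annihilates $H^1_0(V_i)$. Products of different components vanish, so $[a,H^1(V_i)]=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the conjugacy classes of Zariski dense arithmetic representations $\rho$ that are not cohomologically rigid and do not factor through dimension less than $2e(\rho)\dim G$. If there were infinitely many of them then, by Proposition \ref{central}, one of them would satisfy the assumptions of Theorem \ref{criterion}. This is impossible.
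\end{proof}

\begin{Remark}
The factor $e(\rho)$ comes from Lemma \ref{step}, where adjoining $p$-th roots enlarges the lattice only by $\pi^{-1}$. The residue degree does not appear because the Cartier operator carries a linear relation from one embedding of $\FF$ to all the others. We do not know whether the factor $e(\rho)$ can be removed.
\end{Remark}

\end{document}
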